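\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\dep}{\vartriangleleft}
\newcommand{\en}[1]{\|#1\|_{\mathrm{en}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Int}{Int}

\title{Quantitative unique continuation in optimal time for wave operators with anisotropic jumps across rough interfaces}
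\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove logarithmic stability estimates, in the optimal time, for wave operators $\rho(x)\partial_t^2-\dv(a(x)\nabla\cdot)$ whose density $\rho$ and matrix $a$ are piecewise Lipschitz, with arbitrary jumps. If the interfaces and the boundary are disjoint $C^{1,1}$ hypersurfaces, approximate control with precision $\epsilon$ costs at most $e^{C/\epsilon}$, which is optimal. This was known for a scalar piecewise smooth coefficient and an open observation region. Here one may observe on any set of positive measure, and even on sets of any dimension larger than $n-1$. For an arbitrary finite partition into Lipschitz sets, with corners and junctions, we obtain the cost $e^{C/\epsilon^p}$ in the same time. The proofs use only elliptic estimates. The method also gives, for all bounded measurable coefficients, an exact formula for the minimal time in terms of propagation of smallness in thin slabs.
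\end{abstract}

\begin{center}\small\textbf{Keywords}\end{center}
\begin{quotation}\small\noindent
Wave equation, unique continuation, anisotropic media, Lipschitz interfaces, measurable observation sets, cost of approximate control

\medskip\noindent\textbf{Mathematics Subject Classification:} 35B60, 35L05, 35R05, 93B05, 93B07
\end{quotation}

\tableofcontents

\section{Introduction}

Suppose that a wave is recorded on a small set $\omega$ during a time $T$. Unique continuation asserts that the record determines the wave, and its quantitative version tells how much an error in the record can be amplified. By duality, this amounts to bounding the cost of approximate controllability. There are two obstructions. The time cannot be smaller than $2\Lc$, where $\Lc$ is the largest travel time from a point to $\omega$. Moreover, without geometric control, the modulus of stability is in general no better than $1/|\log|$, see \cite{Leb92}.

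The first general results without analyticity, due to Robbiano \cite{Rob91,Rob95} and H\"ormander \cite{Hor92}, turn the wave equation into an elliptic one by a Gaussian transform in time. This method is flexible, but it misses the optimal time. That time was reached by Tataru \cite{Tat95}, with a new type of Carleman estimate for the wave operator itself; see also \cite{RZ98,Hor97}. For smooth coefficients, Laurent and L\'eautaud \cite{LL19} obtained the optimal modulus in the optimal time. Related estimates are proved in \cite{BKL16}, and the constants near the critical time are studied in \cite{FO25}. For Lipschitz coefficients, there are local estimates by Vessella \cite{Ves17}, and a qualitative version of Tataru's theorem is given by Honda and Lu \cite[Appendix A]{HL26}.

For piecewise smooth media, qualitative uniqueness has been used in inverse problems, see for instance \cite{SU11,KK12}. The closest work to ours is that of Filippas \cite{Fil22}. He extended the estimate of \cite{LL19} to $\partial_t^2-\dv_g(c\nabla_g\cdot)$, where $c$ is a \emph{scalar} coefficient, smooth on both sides of a smooth interface. His proof is based on a microlocal Carleman estimate of Tataru's type at the interface.

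The elliptic theory goes further. It covers scalar jumps \cite{LRR10}, anisotropic jumps \cite{LRL13}, piecewise Lipschitz coefficients \cite{DFLVW17,FLVW16,CW20} and measurable observation sets \cite{LM18}. In this article we show that, with a suitable kernel in place of the Gaussian, the passage to the elliptic equation loses nothing, either in the time or in the modulus. We use this to extend the theorem of \cite{Fil22} to all these situations. We then treat interfaces that are merely Lipschitz and that may meet each other or the boundary.

\subsection{Setting and statement of main results}\label{s:setting}

We work in a smooth $n$-dimensional Riemannian manifold with metric $g$. An open set is called \emph{Lipschitz} if, near each of its boundary points, it reads $\{x_n>f(x')\}$ in some smooth chart, with $f$ Lipschitz. Let $\M$ be the closure of a connected, relatively compact Lipschitz open set; $\partial\M$ may be empty. We assume that
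\[
\M=\overline\Omega_1\cup\dots\cup\overline\Omega_J,\qquad\text{and we set}\quad S=\partial\Omega_1\cup\dots\cup\partial\Omega_J\supset\partial\M,
\]
where the $\Omega_j$ are disjoint Lipschitz open sets. A point of $S$ is \emph{regular} if $S=\{x_n=0\}$ near this point, in suitable $C^{1,1}$ coordinates.

Let $\rho$ be a function and $a$ a field of $g$-symmetric endomorphisms, both uniformly positive. We assume that on each $\Omega_j$ they are restrictions of Lipschitz fields. No relation is imposed between different $\Omega_j$. The wave operator is
\[
P=\rho(x)\partial_t^2-\dv_g(a(x)\nabla_g\,\cdot\,).
\]
Let $A\geq0$ be the self-adjoint operator in $L^2=L^2(\M,\rho\,d\mathrm{Vol}_g)$ associated with the form $\int(a\nabla_gu,\nabla_gu)_g\,d\mathrm{Vol}_g$ on $H^1_0(\M)$. We consider
\begin{equation}\label{system}
\partial_t^2u+Au=0,\qquad (u,\partial_tu)_{|t=0}=(u_0,u_1)\in H^1_0\times L^2 .
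\end{equation}
This is the weak form of $Pu=0$, with the Dirichlet condition on $\partial\M$ and with continuity of $u$ and of the conormal flux across the interfaces.

We allow two kinds of observation $\Oc$, each associated with a measure $\nu$.
\begin{enumerate}
\item[(O1)] \emph{Interior observation.} Here $\Oc u=u$, and $\nu\neq0$ is a positive Borel measure on $\M$ such that $\nu(B(x,r))\leq Cr^s$ for all balls, for some $s>n-1$. The main example is the volume restricted to a measurable set $\omega$ of positive measure.
\item[(O2)] \emph{Boundary observation.} Here $\Oc u$ is the normal derivative of $u$, and $\nu$ is the surface measure on a set $\Gamma\subset\partial\M$ of positive measure whose closure consists of regular points.
\end{enumerate}
We write
\[
\|\Oc u\|_{L^2(I)}^2=\int_I\int|\Oc u|^2\,d\nu\,dt,\qquad \Lc=\max_{x\in\M}\dist(x,\supp\nu),
\]
where $\dist$ is the travel time, defined in Section~\ref{s:notation}. The estimate that we are after is
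\begin{equation}\label{main}
\|(u_0,u_1)\|_{L^2\times H^{-1}}\leq Ce^{\kappa\mu^p}\|\Oc u\|_{L^2(0,T)}+\frac C\mu\|(u_0,u_1)\|_{H^1\times L^2},
\end{equation}
for some constants $C,\kappa>0$, all $\mu\geq1$ and all solutions of \eqref{system}.

\begin{thm}[Regular interfaces]\label{t:regular}
Assume that every point of $S$ is regular. For every observation of type \textnormal{(O1)} or \textnormal{(O2)} and every $T>2\Lc$, estimate \eqref{main} holds with $p=1$.
\end{thm}

The main theorem of \cite{Fil22} is the case where $\rho=1$, $a$ is scalar and piecewise smooth, $S$ is smooth, and $\omega$ or $\Gamma$ is open. To our knowledge, Theorem~\ref{t:regular} is new even without interfaces, as soon as the coefficients are only Lipschitz or the observation set is only measurable.

Our second result removes the assumption on $S$, at the price of a power of $\mu$.

\begin{thm}[Arbitrary Lipschitz partitions]\label{t:general}
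For every observation of type \textnormal{(O1)} or \textnormal{(O2)} and every $T>2\Lc$, estimate \eqref{main} holds for some $p\geq1$. If almost every point of $S$ is regular, for the Hausdorff measure $\Hc^{n-1}$, then $p$ can be chosen independent of $T$ and of the observation.
\end{thm}

The last assertion applies, for instance, to partitions into curvilinear polyhedra. We do not determine the best value of $p$ in Theorem~\ref{t:general}, and we do not claim that it can be $1$.

\begin{cor}[Stability and cost of approximate control]\label{c:control}
Let $T>2\Lc$, and let $p$ be given by one of the two theorems. Every nonzero solution of \eqref{system} satisfies
\[
\|(u_0,u_1)\|_{L^2\times H^{-1}}\leq C\|(u_0,u_1)\|_{H^1\times L^2}\left[\log\left(2+\frac{\|(u_0,u_1)\|_{H^1\times L^2}}{\|\Oc u\|_{L^2(0,T)}}\right)\right]^{-1/p}.
\]
Suppose that $\nu$ is the volume on a set $\omega$ of positive measure. Then, for all $\epsilon\in(0,1)$ and $(u_0,u_1)\in H^1_0\times L^2$ of norm $1$, there is $f\in L^2((0,T)\times\omega)$ of norm at most $Ce^{C/\epsilon^p}$ such that the solution of $Pu=\mathbf 1_\omega f$ with these data satisfies $\|(u,\partial_tu)_{|t=T}\|_{L^2\times H^{-1}}\leq\epsilon$.
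\end{cor}

\begin{remark}\label{r:sharp}
Theorem~\ref{t:regular} is sharp in several respects. The factor $e^{\kappa\mu}$ cannot be improved in general \cite{Leb92}. Uniqueness fails for $T<2\Lc$, and at $T=2\Lc$ no cost function works for all open sets (Section~\ref{s:sharp}). One cannot allow $s=n-1$, since $\nu$ could then be carried by the nodal set of an eigenfunction. Finally, for $n\geq3$, Lipschitz coefficients cannot be replaced by H\"older ones, for which eigenfunctions may have compact support \cite{Filo01}.
\end{remark}

Our last result says exactly when, and in which time, the optimal estimate holds in an arbitrary medium. Let $\Vc$ be the space of solutions $v(y)=v(\cdot,y)$ of the elliptic equation
\begin{equation}\label{elliptic}
\partial_y^2v-Av=0,\qquad y\in\R,
\end{equation}
whose Cauchy data at $y=0$ are finite sums of eigenfunctions of $A$. For $\omega\subset\M$ and $h>0$, let $\theta(h)$ be the supremum of those $\theta\in[0,1]$ for which an inequality
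\begin{equation}\label{interp}
\|v(0)\|_{L^2(\M)}\leq C\sup_{|y|\leq h}\|v(y)\|_{L^2(\omega)}^{\theta}\,\sup_{|y|\leq h}\|v(y)\|_{L^2(\M)}^{1-\theta}
\end{equation}
holds on $\Vc$. This is an interpolation inequality of the type introduced in \cite{LR95}.

\begin{thm}[Formula for the minimal time]\label{t:formula}
Assume only that $a$ and $\rho$ are measurable, bounded and uniformly positive. Let $\Oc$ be the restriction to a set $\omega$ of positive measure. Let $T_*\in[0,\infty]$ be the infimum of the times $T$ for which \eqref{main} holds with $p=1$. Then
\[
T_*=\lim_{h\to0}\frac{4h}{\pi}\log\frac1{\theta(h)} .
\]
Moreover $T_*<\infty$ if and only if $\theta(h)>0$ for some $h\in(0,1]$.
\end{thm}

\subsection{Strategy of the proof and organization of the paper}

As in \cite{Rob91}, we associate with a wave $u$ the solution $v(y)=\int k(t-iy)u(t)\,dt$ of \eqref{elliptic}. We use it only in a thin slab $|y|<h$. There, a bound $e^{-N}$ deteriorates over a distance $\ell$ to roughly $\exp(-Ne^{-\pi\ell/2h})$. On the other hand, a kernel that is holomorphic and bounded in the strip $|\operatorname{Im}t|<h$ can decay like $\exp(-\mu e^{\pi|t|/2h})$. This is the classical extremal case of the Phragm\'en--Lindel\"of principle. With such a kernel, observing $u$ for $|t|<T$ gives $N\approx\mu e^{\pi T/2h}$. The two rates match, so that information survives as long as $\ell<T$.

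More generally, an elliptic estimate with H\"older exponent $\theta$ in the slab costs a time of about $\frac{2h}\pi\log\frac1\theta$. A scale invariant estimate, however poor its exponent, therefore costs an arbitrarily short time. Thus the sharp exponent is needed only inside the sets $\Omega_j$. It is obtained from the Carleman estimate of Section~\ref{s:carleman}.

The passage from $v$ to $u$ is carried out in Section~\ref{s:transfer}, where we also prove Theorem~\ref{t:formula}. To iterate local estimates we borrow from \cite{LL19} the idea of a transitive relation that carries only low frequencies. The local estimates are proved in Section~\ref{s:local}. At a Lipschitz interface we only show that a bound $e^{-N}$ becomes $e^{-N^\alpha}$. We compensate for this loss by taking $h\sim1/\log\mu$, which produces the power $\mu^p$. Section~\ref{s:global} contains the global argument. The elliptic results that we quote are stated in Appendix~\ref{s:appendix}.

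\subsection{Some notations and definitions}\label{s:notation}

We define $\dist(x,x')$ as the supremum of $\psi(x)-\psi(x')$ over the Lipschitz functions $\psi$ on $\M$ such that
\begin{equation}\label{eikonal}
(a\nabla_g\psi,\nabla_g\psi)_g\leq\rho\quad\text{almost everywhere.}
\end{equation}
In the setting of \cite{Fil22} this is the path distance used there. Indeed, the variation of $\psi$ along a path is at most the travel time along it, and the path distance to a fixed point satisfies \eqref{eikonal}. Balls and neighborhoods refer to $g$, or to the Euclidean metric when a chart has been chosen.

The norm of $H^{\pm1}$ is $\|(1+A)^{\pm1/2}\cdot\|_{L^2}$, and $\en u=\|(u_0,u_1)\|_{H^1\times L^2}$. One has $\en{u(t+\cdot)}\leq C(1+|t|)\en u$. Both kinds of observation satisfy
\begin{equation}\label{adm}
\|\Oc u\|_{L^2(0,1)}\leq C\en u .
\end{equation}
For (O1) this follows from the trace inequality $\|F\|_{L^1(\nu)}\leq C\|F\|_{W^{1,1}}$ \cite[Section 1.4]{Maz11}, applied to $F=|u|^2$. For (O2) it is the usual hidden regularity, given by the multiplier identity \cite{Lio88} with a vector field supported near $\overline\Gamma$, where the coefficients are Lipschitz and the boundary is $C^{1,1}$.

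By density, it suffices to prove \eqref{main} on the space $\Wc$ of waves whose data are finite sums of eigenfunctions. Such a wave is entire in $t$, and $y\mapsto u(iy)$ belongs to $\Vc$. We set $\hat k(\xi)=\int k(t)e^{-it\xi}dt$. If $k$ is even and $(1+|t|)k\in L^1$, then
\begin{equation}\label{conv}
\int k(t)u(z+t)\,dt=\hat k(\sqrt A)u(z),\qquad u\in\Wc,\ z\in\mathbb C .
\end{equation}

In a chart, equation \eqref{elliptic} reads $\dv(\mathbf a\nabla v)=0$ in the $n+1$ variables $(x,y)$, with the symmetric matrix $\mathbf a=\sqrt{\det g}\,\operatorname{diag}(ag^{-1},\rho)$. We call the chart \emph{normalized} at $x_0$ if $\mathbf a(x_0)$ is a multiple of the identity. This can be achieved by a linear change of $x$, and we then divide the equation by a constant so that $\mathbf a(x_0)=I$. In such a chart, \eqref{eikonal} at $x_0$ means $|d\psi(x_0)|\leq1$.

\section{The Carleman estimate}\label{s:carleman}

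We need a classical estimate \cite[Chapter 8]{Hor63} in a form that is uniform under Lipschitz perturbations and allows a source in divergence form. We include the proof. All functions in this section are real valued.

\begin{prop}\label{p:carleman}
Let $O\subset\R^{n+1}$ be a bounded open set and $K\subset O$ a compact set. Let $\phi$ be smooth near $\overline O$, with $\nabla\phi\neq0$. Setting $e_0=\nabla\phi/|\nabla\phi|$, assume that on $\overline O$
\begin{equation}\label{pseudo}
\phi''(e_0,e_0)+\phi''(e,e)>0\quad\text{for all unit vectors }e\perp e_0 .
\end{equation}
There exist $\eta,C,\tau_0>0$ with the following property. Let $b$ be a symmetric matrix with $\|b-I\|_{W^{1,\infty}(O)}\leq\eta$. If $w\in H^1$ and $f,F\in L^2$ are supported in $K$ and $\dv(b\nabla w)=f+\dv F$, then
\begin{equation}\label{carleman}
\tau^{1/2}\|e^{\tau\phi}w\|_{L^2}\leq C\left(\|e^{\tau\phi}f\|_{L^2}+\|e^{\tau\phi}F\|_{L^2}\right),\qquad\tau\geq\tau_0 .
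\end{equation}
\end{prop}

\begin{proof}
We write $\|\cdot\|$ for the $L^2$ norm and $\|W\|_\tau^2=\|\nabla W\|^2+\tau^2\|W\|^2$.

\smallskip\noindent\textbf{Step 1: Sources in $L^2$.} Let $w\in C_0^\infty(O)$, $W=e^{\tau\phi}w$ and $H=b\nabla\phi$. Then
\[
e^{\tau\phi}\dv(b\nabla w)=G-\tau(\dv H)W,\qquad G=QW-2\tau H\cdot\nabla W,\qquad Q=\dv(b\nabla\cdot)+\tau^2H\cdot\nabla\phi .
\]
Let $2c_0>0$ be a lower bound in \eqref{pseudo}, and set $\vartheta=\phi''(e_0,e_0)-c_0$. We use the multiplier $MW=-2H\cdot\nabla W-(\Delta\phi+2\vartheta)W$. Integration by parts gives, with summation over repeated indices,
\[
(QW,-2H\cdot\nabla W)=\int2b^{jk}\partial_jH^l\,\partial_kW\partial_lW-\partial_l(H^lb^{jk})\partial_jW\partial_kW+\tau^2\dv\big((H\cdot\nabla\phi)H\big)W^2 .
\]
This involves at most one derivative of $b$. Adding the zero order part of $M$ and replacing $b$ by $I$, we find
\[
(QW,MW)=2\int\Big(\phi''(\nabla W,\nabla W)+\vartheta|\nabla W|^2+c_0\tau^2|\nabla\phi|^2W^2\Big)+O(\eta+\tau^{-1})\|W\|_\tau^2 .
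\]
The form $\phi''+\vartheta I$ is at least $c_0$ on $e_0^\perp$. For small $\eta$ and large $\tau$, the right hand side is therefore at least $2c\|W\|_\tau^2-C\|H\cdot\nabla W\|^2$. Also $(-2\tau H\cdot\nabla W,MW)\geq3\tau\|H\cdot\nabla W\|^2-C\tau\|W\|^2$. Hence
\[
c\|W\|_\tau^2+\tau\|H\cdot\nabla W\|^2\leq(G,MW)\leq C\|G\|\,(\|H\cdot\nabla W\|+\|W\|),
\]
so that $\tau^{1/2}\|W\|_\tau\leq C\|G\|$. Absorbing the term $\tau(\dv H)W$, we obtain
\begin{equation}\label{carl0}
\tau^{3/2}\|e^{\tau\phi}w\|\leq C\|e^{\tau\phi}\dv(b\nabla w)\| .
\end{equation}
By density this holds for all $w\in H^2$ with compact support in $O$.

\smallskip\noindent\textbf{Step 2: General sources.} Set $E=\|e^{\tau\phi}f\|+\|e^{\tau\phi}F\|$. For a large fixed $L$, let $w_1\in H^1_0(O)$ solve $\dv(b\nabla w_1)-L\tau^2w_1=f+\dv F$. Testing against $e^{2\tau\phi}w_1$ gives
\[
\|e^{\tau\phi}\nabla w_1\|+\tau\|e^{\tau\phi}w_1\|\leq CE .
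\]
Take $\chi\in C_0^\infty(O)$ equal to $1$ near $K$. Then $w_2=w-\chi w_1$ satisfies
\[
\dv(b\nabla w_2)=-L\tau^2\chi w_1-2b\nabla\chi\cdot\nabla w_1-w_1\dv(b\nabla\chi).
\]
Thus $w_2\in H^2$, and \eqref{carl0} yields $\tau^{3/2}\|e^{\tau\phi}w_2\|\leq C\tau E$. This proves \eqref{carleman}.
\end{proof}

We shall use two weights. The first is $\phi=|Z-Z_0|^{-1}$, for which the sum in \eqref{pseudo} equals $|Z-Z_0|^{-3}$. The second is adapted to a slab.

\begin{lem}\label{l:weight}
For $\beta>1$, the function $\phi(X,Y)=e^{-\beta|X|}\cos Y$ satisfies \eqref{pseudo} in $\{|X|\geq1,\ |Y|<\pi/2\}\subset\R^n\times\R$.
\end{lem}

\begin{proof}
The plane spanned by the radial direction and $\partial_Y$ contains $e_0$ and is stable under $\phi''$. The trace of $\phi''$ on this plane is $(\beta^2-1)\phi>0$, which gives \eqref{pseudo} for $e$ in the plane. On the orthogonal complement, $\phi''=-\beta\phi/|X|\geq-\beta\phi$, while
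\[
\phi''(e_0,e_0)=\phi\,\frac{\beta^4\cos^2Y+(2\beta^2-1)\sin^2Y}{\beta^2\cos^2Y+\sin^2Y}\geq\beta^2\phi .
\]
This gives \eqref{pseudo} for $e$ in the complement. The general case is a convex combination of these two.
\end{proof}

\section{From elliptic estimates to wave estimates}\label{s:transfer}

No regularity of the coefficients is used in this section. An \emph{observation} is here any linear map $\Oc$, from finite sums of eigenfunctions to a Hilbert space, that satisfies \eqref{adm}. When $\Oc$ is the restriction to a measurable set $U$, with values in $L^2(U)$, we write $U$ in place of $\Oc$.

\subsection{A relation of dependence}

\begin{definition}
Let $V\subset\M$ be measurable, $T>0$ and $p\geq1$. We write $V\dep_{T,p}\Oc$ if there is a constant $C$ such that, for every $\mu\geq1$, one can find a function $m$ on $[0,\infty)$ with $|m|\leq C$, $m=1$ on $[0,\mu]$, and
\begin{equation}\label{dep}
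\|m(\sqrt A)u(0)\|_{L^2(V)}\leq Ce^{C\mu^p}\|\Oc u\|_{L^2(-T,T)}+Ce^{-\mu}\en u,\qquad u\in\Wc .
\end{equation}
\end{definition}

It is enough to check this for large $\mu$. The relation persists if $V$ is decreased or if $T$ or $p$ is increased.

\begin{lem}\label{l:rules}
\begin{enumerate}
\item If $V_2\dep_{T_2,p_2}V_1$ and $V_1\dep_{T_1,p_1}\Oc$, then $V_2\dep_{T_1+T_2,\,p_1p_2}\Oc$.
\item If $V_j\dep_{T,p}\Oc$ for finitely many sets $V_j$, then $\bigcup_jV_j\dep_{T+\delta,p}\Oc$ for all $\delta>0$.
\item If $\M\dep_{T_0,p}\Oc$, then \eqref{main} holds for all $T>2T_0$.
\end{enumerate}
\end{lem}

\begin{proof}
1. Let $m_2$ and $C$ be given by the first relation at level $\mu$, and $m_1$ by the second one at level $\mu_1=C\mu^{p_2}+\mu$. Apply the first estimate to the wave $m_1(\sqrt A)u$, and then the second one to $u(t+\cdot)$ for $|t|\leq T_2$. This gives \eqref{dep} with $m=m_1m_2$, since $e^{C\mu^{p_2}}e^{-\mu_1}=e^{-\mu}$.

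2. We use a cutoff of Ehrenpreis type. Let $L=e/\delta$, $l=\lceil\mu\rceil+1$ and
\[
k(t)=\frac{\sin((\mu+lL)t)}{\pi t}\left(\frac{\sin Lt}{Lt}\right)^l .
\]
Then $m=\hat k$ is the convolution of $\mathbf 1_{[-\mu-lL,\mu+lL]}$ with a probability measure on $[-lL,lL]$. So $0\leq m\leq1$, $m=1$ on $[0,\mu]$, and $m=0$ beyond $\mu+2lL$. Moreover $|k|\leq C\mu$ and $\int_{|t|>\delta}(1+|t|)|k|\,dt\leq Ce^{-\mu}$. Let $m_j$ be associated with $V_j$ at level $2\mu+2lL\leq C\mu$. Since $m=mm_j$, identity \eqref{conv} gives
\[
m(\sqrt A)u(0)=\int k(t)\,m_j(\sqrt A)u(t)\,dt .
\]
We bound the $L^2(V_j)$ norm of the integrand by \eqref{dep} for $|t|\leq\delta$ and by the energy for $|t|>\delta$. We then sum over $j$.

3. Let $\Pi_\mu=\mathbf 1_{[0,\mu]}(\sqrt A)$ and $I=(T_0,T-T_0)$. For $t\in I$, apply \eqref{dep} to $u(t+\cdot)$; its left hand side dominates $\|\Pi_\mu u(t)\|_{L^2}$. Uniformly in $\xi\geq0$,
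\[
\int_I\Big|z_0\cos\xi t+z_1\frac{\sin\xi t}{\xi}\Big|^2dt\geq c\Big(|z_0|^2+\frac{|z_1|^2}{1+\xi^2}\Big),\qquad z_0,z_1\in\mathbb C .
\]
Expanding in eigenfunctions, we deduce
\[
\|(\Pi_\mu u_0,\Pi_\mu u_1)\|_{L^2\times H^{-1}}\leq Ce^{C\mu^p}\|\Oc u\|_{L^2(0,T)}+Ce^{-\mu}\en u .
\]
The remaining frequencies contribute at most $\mu^{-1}\en u$.
\end{proof}

\subsection{The transfer principle}

\begin{lem}\label{l:kernel}
For $\gamma,\mu\geq1$ set
\[
k(t)=\frac{\sin(3\gamma\mu t)}{\pi t}\,G(t),\qquad G(t)=e^{\mu(1-\cosh\gamma t)} .
\]
There is an absolute constant $C$ such that $|\hat k|\leq C$ on $\R$ and $|1-\hat k|\leq Ce^{-\mu}$ on $[-\mu,\mu]$. Furthermore,
\begin{equation}\label{kbound}
|k(t+iy)|\leq\gamma e^{7\mu}\exp(-\mu\cos\sigma\cosh\gamma t)\qquad\text{if }\gamma|y|\leq\sigma<\pi/2 .
\end{equation}
\end{lem}

\begin{proof}
The function $G$ is an average of indicator functions of symmetric intervals. Hence the bound on $\hat k$ follows from the boundedness of the sine integral. Shifting the contour by $\pm i/\gamma$ gives $|\hat G(\eta)|\leq C\gamma^{-1}e^{\mu-|\eta|/\gamma}$. Since $G(0)=1$, for $|\xi|\leq\mu$ we get
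\[
|1-\hat k(\xi)|=\frac1{2\pi}\Big|\int_{|\eta-\xi|>3\gamma\mu}\hat G(\eta)\,d\eta\Big|\leq\int_{|\eta|>2\gamma\mu}|\hat G(\eta)|\,d\eta\leq Ce^{-\mu}.
\]
Finally, at $t+iy$ the first factor of $k$ has modulus at most $\gamma\mu e^{3\pi\mu/2}$, and $|G(t+iy)|=\exp(\mu-\mu\cos\gamma y\cosh\gamma t)$. As $2+3\pi/2<7$, this proves \eqref{kbound}.
\end{proof}

For $h>0$ and $N\geq0$ we set
\[
\Vc(h,N,\Oc)=\{v\in\Vc:\ \|v(y)\|_{L^2(\M)}\leq1\text{ and }\|\Oc v(y)\|\leq e^{-N}\text{ for }|y|\leq h\}.
\]

\begin{prop}\label{p:transfer}
Let $V\subset\M$ be measurable.
\begin{enumerate}
\item Fix $h,\theta\in(0,1]$. Suppose that $\|v(0)\|_{L^2(V)}\leq Ce^{-\theta N}$ for all $N\geq0$ and $v\in\Vc(h,N,\Oc)$. Then, for every $\sigma\in[1,\pi/2)$,
\[
V\dep_{T,1}\Oc\qquad\text{with}\quad T=\frac h\sigma\log\frac{32}{\theta\cos\sigma}.
\]
\item Fix $\ell>0$ and $\alpha\in(0,1]$. Suppose that $\|v(0)\|_{L^2(V)}\leq Ch^{-C}\exp(-e^{-\ell/h}N^\alpha)$ for all small $h$, all $N\geq0$ and $v\in\Vc(h,N,\Oc)$. Then
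\[
V\dep_{T,p}\Oc\qquad\text{with}\quad T=2\ell/\alpha,\quad p=1+2/\alpha .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mu$ be large. In the second case we choose $\sigma=1$ and $h=\ell/\log(100\mu)$. In both cases we set $\gamma=\sigma/h$ and $N=\frac14\mu e^{\gamma T}\cos\sigma$, and we take $k$ from Lemma~\ref{l:kernel}. For $u\in\Wc$, identity \eqref{conv} and a shift of contour give
\[
v(y):=\hat k(\sqrt A)u(iy)=\int k(t-iy)u(t)\,dt,\qquad|y|\leq h .
\]
We have $\mu\cos\sigma\cosh\gamma t\geq\cos\sigma\cosh t$ for all $t$, and $\mu\cos\sigma\cosh\gamma t\geq N+\frac12\cos\sigma\cosh t$ for $|t|\geq T$. We use \eqref{kbound}, together with \eqref{adm} on each unit interval of time. For $|y|\leq h$ this yields
\[
\|v(y)\|_{L^2(\M)}\leq C\gamma e^{7\mu}\en u,\qquad\|\Oc v(y)\|\leq C\gamma e^{7\mu}\big(\|\Oc u\|_{L^2(-T,T)}+e^{-N}\en u\big).
\]
Thus $v$, divided by $C\gamma e^{7\mu}(e^N\|\Oc u\|_{L^2(-T,T)}+\en u)$, belongs to $\Vc(h,N,\Oc)$.

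In the first case $\gamma$ is fixed and $\theta N=8\mu$. In the second case $\gamma=O(\log\mu)$ and $N=\frac14\mu(100\mu)^{2/\alpha}\cos1\leq C\mu^p$, so that $e^{-\ell/h}N^\alpha\geq12\mu$. In both cases the hypothesis gives
\[
\|\hat k(\sqrt A)u(0)\|_{L^2(V)}\leq Ce^{-\mu}\big(e^N\|\Oc u\|_{L^2(-T,T)}+\en u\big).
\]
We take $m=1$ on $[0,\mu]$ and $m=\hat k$ elsewhere. By Lemma~\ref{l:kernel}, $m$ is uniformly bounded and $|m-\hat k|\leq Ce^{-\mu}$. This proves \eqref{dep}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:formula}}

Suppose that $h\leq1$ and $\theta(h)>0$. Proposition~\ref{p:transfer} with $\theta=\theta(h)/2$ and Lemma~\ref{l:rules} give
\[
T_*\leq\frac{2h}\sigma\log\frac{64}{\theta(h)\cos\sigma}<\infty .
\]
Letting $h\to0$ and then $\sigma\to\pi/2$, we get $T_*\leq\liminf\frac{4h}\pi\log\frac1{\theta(h)}$.

Conversely, assume \eqref{main} with $p=1$ in time $T$. Let $h\leq1$, $v\in\Vc(h,N,\omega)$ and $f=v(0)$. The even part $\cosh(y\sqrt A)f$ of $v$ also lies in $\Vc(h,N,\omega)$. Hence $u(z)=\cos(z\sqrt A)f$ satisfies $\|u(z)\|_{L^2(\M)}\leq1$ for $|\operatorname{Im}z|\leq h$, and $\|u(iy)\|_{L^2(\omega)}\leq e^{-N}$ for $|y|\leq h$. In the half strip $\{\operatorname{Re}z>0,\ |\operatorname{Im}z|<h\}$, the function
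\[
\log\|u(z)\|_{L^2(\omega)}+N\operatorname{Re}e^{-\pi z/2h}
\]
is subharmonic and bounded above, and it is nonpositive on the boundary. It is therefore nonpositive. Since $u$ is even, $\|u(t)\|_{L^2(\omega)}\leq e^{-N_1}$ for $|t|\leq T/2$, where $N_1=Ne^{-\pi T/4h}$.

After a translation in time, \eqref{main} gives $\|f\|_{L^2}\leq C_1e^{\kappa\mu-N_1}+C_1\mu^{-1}\|f\|_{H^1}$, with $C_1\geq1$ independent of $h$. Since $\|\cosh(h\sqrt A)f\|_{L^2}\leq1$, splitting the spectrum at $\Lambda\geq1$ gives $\|f\|_{H^1}\leq2\Lambda\|f\|_{L^2}+C_he^{-h\Lambda/2}$. We choose $\Lambda=N_1/(4C_1\kappa+1)$ and $\mu=4C_1\Lambda$, and obtain $\|f\|_{L^2}\leq C_he^{-h\Lambda/2}$. This bound is trivial if $\Lambda<1$. Thus \eqref{interp} holds with an exponent that gives
\[
\theta(h)\geq c\,h\,e^{-\pi T/4h},\qquad0<h\leq1 .
\]
Therefore $\limsup\frac{4h}\pi\log\frac1{\theta(h)}\leq T$, and the theorem follows. \qed

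\section{The local quantitative estimates}\label{s:local}

We return to the setting of Section~\ref{s:setting}. When checking the hypotheses of Proposition~\ref{p:transfer} we may assume that $v$ is real, by taking real and imaginary parts. We write $B_r$ for the ball of radius $r$ centered at the origin of $\R^{n+1}$.

\subsection{The sharp estimate away from the interfaces}

\begin{prop}\label{p:inside}
Let $x_0\in\M\setminus S$ and $\epsilon>0$, and use a chart normalized at $x_0$. There is $R>0$ such that, whenever $|x_1-x_0|$ and $r$ are small enough,
\[
B(x_1,(R+2)r)\dep_{(1+\epsilon)Rr,\,1}B(x_1,2r).
\]
\end{prop}

\begin{proof}
Choose $\beta>1$ and $\sigma\in[1,\pi/2)$ with $\pi\beta/(2\sigma)<1+\epsilon$. Then choose $R$ so large that
\begin{equation}\label{choiceR}
\frac\pi{2\sigma}\log\frac{32}{\theta\cos\sigma}\leq(1+\epsilon)R,\qquad\text{where }\theta=\tfrac14e^{-\beta(R+3)} .
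\end{equation}
We use the variables $(X,Y)=(x-x_1,y)/r$, the weight $\phi$ of Lemma~\ref{l:weight}, and the compact set
\[
K=\{|X|\geq1,\ |Y|<\pi/2,\ \phi\geq\theta/2\}.
\]
As $x_1\to x_0$ and $r\to0$, the rescaled matrix $b$ tends to $I$ in $W^{1,\infty}$ near $K$. So Proposition~\ref{p:carleman} applies. Let $\chi$ be a smooth cutoff supported in $K$ and equal to $1$ on $K\cap\{|X|\geq2,\ \phi\geq\theta\}$.

Set $h=\pi r/2$ and let $v\in\Vc(h,N,B(x_1,2r))$. We may assume that $N\geq\tau_0$. We have
\[
\dv(b\nabla(\chi v))=\dv(2v\,b\nabla\chi)-v\dv(b\nabla\chi).
\]
On the support of $\nabla\chi$, either $|X|\leq2$, where $v=O(e^{-N})$ in $L^2$ and $\phi\leq1$, or else $\phi\leq\theta$. Taking $\tau=N$ in \eqref{carleman}, we get $\|e^{N\phi}\chi v\|_{L^2}\leq Ce^{\theta N}$. Here $C$ may depend on $r$.

On $\{|X|\leq R+3,\ |Y|\leq1\}$ we have $\phi\geq2\theta$, and $\chi=1$ unless $|X|\leq2$. So the $L^2$ norm of $v$ on this set is $O(e^{-\theta N})$. By \eqref{moser}, $|v(\cdot,0)|\leq Ce^{-\theta N}$ for $|X|\leq R+2$. We conclude by Proposition~\ref{p:transfer}(1) and \eqref{choiceR}.
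\end{proof}

\subsection{Regular points of the interfaces and of the boundary}

Near a regular point of $\partial\M$, we write $\M=\{x_n\geq0\}$ in $C^{1,1}$ coordinates and extend $v$ as an odd function of $x_n$. The extension solves $\dv(\mathbf a\nabla v)=0$, where the entries $\mathbf a^{jn}=\mathbf a^{nj}$ with $j\neq n$ are extended as odd functions and the others as even functions. The boundary thus becomes an anisotropic interface.

\begin{prop}\label{p:regular}
Let $x_0\in\partial\Omega_j$ be regular and let $\epsilon>0$. There exist a compact set $U\subset\Omega_j\cap B(x_0,\epsilon)$ and a neighborhood $V$ of $x_0$ in $\M$ such that $V\dep_{\epsilon,1}U$.
\end{prop}

\begin{proof}
We choose $C^{1,1}$ coordinates centered at $x_0$ in which $\Omega_j=\{x_n>0\}$, and we reflect $v$ if $x_0\in\partial\M$. The matrix $\mathbf a$ is Lipschitz on each side of $\{x_n=0\}$. Apply Lemma~\ref{l:three} with $W=B(0,h)\times(-h,h)$, and let $U$ be the projection of the compact set $K$ given there. Together with \eqref{moser}, this gives $|v(\cdot,0)|\leq C_he^{-\theta N}$ on a neighborhood $V$ of $x_0$, for all $v\in\Vc(h,N,U)$. Since $\theta$ is independent of $h$, the time given by Proposition~\ref{p:transfer}(1) is $O(h)$. It remains to take $h$ small.
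\end{proof}

\subsection{The observation set}

We now use the results of \cite{LM18}, as Burq and Moyano did for the heat equation \cite{BM23}. We must in addition keep the exponent fixed at arbitrarily small scales.

\begin{prop}\label{p:source}
Let $\Oc$ be of type \textnormal{(O1)} or \textnormal{(O2)}, $x_0\in\supp\nu$ and $\epsilon>0$. There is a nonempty open set $V\subset\M\cap B(x_0,\epsilon)$ such that $V\dep_{\epsilon,1}\Oc$.
\end{prop}

\begin{proof}
It suffices to treat a dense set of points $x_0$ in $\supp\nu$.

\smallskip\noindent\textbf{Interior observation.} Since $s>n-1$, we have $\nu(S)=0$, and we may assume that $x_0\notin S$. In a chart, let $\nu'$ be the restriction of $\nu$ to a small ball $B(x_0,r_0)$. Set
\[
L=\sup_{x,r}r^{-s}\nu'(B(x,r))\in(0,\infty).
\]
The radii $r\leq r_0$ suffice to compute this supremum. We choose a ball with $r\leq r_0$ and $\nu'(B(x_1,r))\geq Lr^s/2$; in particular $|x_1-x_0|\leq2r_0$. In the variables $(X,Y)=(x-x_1,y)/r$, let $\lambda$ be the restriction of $\nu'\otimes dy$ to $\{|X|<1,\ |Y|<1\}$, normalized to have mass $1$. A ball of radius $\varrho$ has $\lambda$-measure at most $2\varrho^{s+1}$.

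Let $v\in\Vc(4r,N,\Oc)$. By \eqref{moser}, $|v|\leq C_r$ in $B_3$. By Chebyshev's inequality, $|v|\leq C_re^{-N}$ on a set $E\subset B_2$ with $\lambda(E)\geq1/2$. The Hausdorff content of $E$ satisfies $\Hc_\infty^{s+1}(E)\geq1/4$. Since $s+1>n$, Lemma~\ref{l:LM} gives $|v|\leq C_re^{-\theta N}$ in $B_2$, with $\theta$ independent of $r_0$ and $r$. Hence $B(x_1,r)\dep_{Cr,1}\Oc$ with $C$ independent of $r_0$. We take $r_0$ small.

\smallskip\noindent\textbf{Boundary observation.} We may assume that $x_0$ is a density point of $\Gamma$. We flatten the boundary, with $x_0=0$. As in \cite{AE97,BM23}, we can arrange that $\mathbf a^{jn}=0$ on $\{x_n=0\}$ for $j\neq n$. To do so, set $F=(\mathbf a^{jn}/\mathbf a^{nn})_{j<n}|_{x_n=0}$, take $\zeta\in C_0^\infty(\R^{n-1})$ with integral $1$, and pull back by
\[
x\longmapsto\Big(x'+x_n\int F(x'-x_n\xi)\zeta(\xi)\,d\xi,\ x_n\Big).
\]
This map is a local $C^{1,1}$ diffeomorphism, because the integral has bounded first derivatives and second derivatives $O(1/|x_n|)$. On the boundary it is the identity and its $x_n$ derivative is the conormal direction $(F,1)$, which gives the claim.

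The odd extension of $v$ now solves an equation with Lipschitz coefficients. In particular it is $C^1$, and $|\nabla v|\leq C|\Oc v|$ on $\Gamma\times\R$. We rescale around $x_0$ by a small $r$ and define $\lambda$ as above, with $\nu$ in place of $\nu'$. As $x_0$ is a density point, a ball of radius $\varrho$ has $\lambda$-measure at most $C\varrho^n$, uniformly in $r$. For $v\in\Vc(4r,N,\Oc)$ we thus have $|\nabla v|\leq C_re^{-N}$ on a set $E\subset B_2$ with $\Hc^n_\infty(E)\geq c$. Also $|\nabla v|\leq C_r$ in $B_3$ by interior estimates. Lemma~\ref{l:LM} gives $|\nabla v|\leq C_re^{-\theta N}$ in $B_2$. The same bound holds for $v$, which vanishes on $\{x_n=0\}$, and we conclude as before.
\end{proof}

\subsection{Lipschitz interfaces, corners and junctions}

This subsection is not needed for Theorem~\ref{t:regular}. We first approach $S$ from one side.

\begin{lem}\label{l:approach}
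There is $C_0\geq1$, depending only on the medium, with the following property. For $x_0\in\partial\Omega_j$ and small $r>0$, there is a compact set $U_j\subset\Omega_j\cap B(x_0,C_0r)$ such that, if $0<h\leq r$ and $v\in\Vc$ satisfies
\begin{equation}\label{suphyp}
|v|\leq1\ \text{ on }\M\times(-h,h),\qquad|v|\leq e^{-N}\ \text{ on }U_j\times(-h,h),
\end{equation}
then for all $\delta\in(0,1]$
\[
|v(x,y)|\leq C_0\exp(-\delta^{C_0}N_1),\qquad N_1:=e^{-C_0r/h}N,
\]
whenever $|y|\leq h/2$ and $x\in\Omega_j\cap B(x_0,r)$ is at distance at least $\delta h$ from $\partial\Omega_j$.
\end{lem}

\begin{proof}
We use one of finitely many charts, translated so that $x_0=0$, in which $\Omega_j=\{x_n>f(x')\}$. Changes of the distances by bounded factors are harmless, since $r/h\geq1$. For a large constant $L$, the ball $U_j=\overline B(Lre_n,2r)$ lies in $\Omega_j$. For $0\leq t\leq Lr$, the point $x+te_n$ is at distance at least $c(\delta h+t)$ from $\partial\Omega_j$.

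We go from $t=Lr$ down to $t=0$ along a chain of balls of $\R^{n+1}$, with centers $(x+te_n,y)$ and radii $c'\min(h,\delta h+t)$. For small $c'$, the tripled balls lie in $\Omega_j\times(-h,h)$, and the first ball lies in $U_j\times(-h,h)$. With $l\leq C(r/h+\log(1/\delta))$ balls, we can arrange that each one lies in the double of the previous one. By the three ball inequality (Lemma~\ref{l:LM}), each step turns a bound $\varepsilon$ into $C\varepsilon^\theta$. Hence $|v(x,y)|\leq C^{1/(1-\theta)}\exp(-\theta^lN)$.
\end{proof}

\begin{prop}\label{p:rough}
Let $x_0\in S$ and $\epsilon>0$.
\begin{enumerate}
\item There exist a compact set $U\subset\M\setminus S$ and a neighborhood $V$ of $x_0$ in $\M$ such that $V\dep_{\epsilon,p_0}U$, where $p_0=2C_0+3$.
\item Suppose that $x_0\in\Int\M$ belongs to $\overline\Omega_j$ and $\overline\Omega_k$, with $j\neq k$, and to no other $\overline\Omega_i$. There exist a compact set $U\subset\Omega_j\cap B(x_0,\epsilon)$, a nonempty open set $V\subset\Omega_k\cap B(x_0,\epsilon)$ and $p\geq1$ such that $V\dep_{\epsilon,p}U$.
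\end{enumerate}
\end{prop}

\begin{proof}
Let $r$ be small. We take for $U$ a small compact neighborhood of $U_j$ in the second case. In the first case we take a small compact neighborhood of the union of all the $U_j$ with $x_0\in\partial\Omega_j$. If $h$ is small and $v\in\Vc(2h,N,U)$, then $ch^{(n+1)/2}v$ satisfies \eqref{suphyp}, by \eqref{moser}. It therefore suffices to prove that \eqref{suphyp} implies
\begin{equation}\label{goal}
|v(\cdot,0)|\leq C\exp(-e^{-Cr/h}N_1^\alpha)\quad\text{on }V,
\end{equation}
with $V$ independent of $h$ and $N$. Here and below, $\alpha$ and the constants are independent of $r$, $h$ and $N$. Indeed, Proposition~\ref{p:transfer}(2) then gives the relation with $p=1+2/\alpha$ in a time $O(r)$. In proving \eqref{goal} we may assume that $N_1$ is large, since $|v|\leq1$.

\smallskip\noindent\textbf{Proof of 1.} The argument is that of Landis' growth lemma for narrow domains. Set $\alpha=1/(C_0+1)$ and $\delta=N_1^{-\alpha}$, so that $\delta^{C_0}N_1=N_1^\alpha$. The function
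\[
w=\big(|v|-C_0e^{-N_1^\alpha}\big)_+,
\]
extended by zero outside $\M\times\R$, is a nonnegative subsolution. By Lemma~\ref{l:approach}, in $B(x_0,r)\times(-h/2,h/2)$ it vanishes outside the $\delta h$-neighborhood of $S\times\R$. Since $S$ is a finite union of Lipschitz graphs, this neighborhood fills at most a fraction $C/L$ of any ball of radius $L\delta h$. For a large fixed $L$, inequality \eqref{moser} gives
\[
w(z)\leq\tfrac12\sup_{B(z,L\delta h)}w
\]
whenever this ball lies in the cylinder. Starting from $z=(x,0)$ with $x\in V=\M\cap B(x_0,r/2)$, we can iterate at least $c/\delta$ times. Hence $|v(x,0)|\leq Ce^{-cN_1^\alpha}$, which implies \eqref{goal}.

\smallskip\noindent\textbf{Proof of 2.} We treat the jump of the coefficients as a source term. Take a chart centered at $x_0$ and normalized at $x_0$ for the coefficients of $\Omega_k$. After a rotation we have, locally, $\Omega_j=\{x_n>f(x')\}$ and $\Omega_k=\{x_n<f(x')\}$ with $f$ Lipschitz. Indeed, Lipschitz epigraphs are characterized by their stability under addition of an open cone, and this property survives linear changes of variables.

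We use the variable $Z=(x,y)/(c_1h)$, with $c_1$ so small that $B_9$ corresponds to a subset of $B(x_0,r)\times(-h/2,h/2)$. Let $D_+$ be the image of $\Omega_j\times\R$, and let $\Sigma_\delta$ be the $\delta$-neighborhood of the rescaled interface. Let $b$ be the rescaling of a Lipschitz extension of $\mathbf a|_{\Omega_k}$. Then $\|b-I\|_{W^{1,\infty}(B_9)}=O(h)$, and $b=\mathbf a$ outside $D_+$. Fix $c_2\in(0,1/4)$, depending only on the Lipschitz constant of $f$, such that $B(e_n,4c_2)\subset D_+$. For small $h$, Proposition~\ref{p:carleman} applies with
\[
\phi=|Z-e_n|^{-1},\qquad K=\{c_2\leq|Z-e_n|\leq5\},\qquad O=\{c_2/2<|Z-e_n|<6\}.
\]
Let $\chi$ be a smooth cutoff supported in $K$ and equal to $1$ for $2c_2\leq|Z-e_n|\leq4$. Since $\dv(\mathbf a\nabla v)=0$,
\begin{equation}\label{eqcross}
\dv(b\nabla(\chi v))=\nabla\chi\cdot\mathbf a\nabla v+\dv\big(v\,b\nabla\chi+\chi(b-\mathbf a)\nabla v\big).
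\end{equation}

With $q$ as in \eqref{meyers}, we set $\tau=N_1^\alpha$ and $\delta=\tau^{-1-1/q}$, where $\alpha>0$ is so small that $\delta^{C_0}N_1\geq\tau^2$. Lemma~\ref{l:approach} and Caccioppoli's inequality give
\[
\|v\|_{H^1((B_8\cap D_+)\setminus\Sigma_\delta)}\leq C\delta^{-1}e^{-c\tau^2},\qquad\|v\|_{H^1(B_8)}\leq C .
\]
The first bound stays bounded after multiplication by $\sup_Oe^{\tau\phi}=e^{2\tau/c_2}$, and it covers the ball $B(e_n,2c_2)$. We use the second bound where $|Z-e_n|\geq4$, that is, where $\phi\leq1/4$. These two bounds control $(1-\chi)v$ and all the sources in \eqref{eqcross}, except for the part of the last one that lies in $\Sigma_\delta$. So \eqref{carleman} yields
\begin{equation}\label{absorb}
\tau^{1/2}\|e^{\tau\phi}v\|_{L^2(O)}\leq C\|e^{\tau\phi}\nabla v\|_{L^2(K\cap\Sigma_\delta)}+C\tau^{1/2}e^{\tau/4}.
\end{equation}

We cover $K$ by balls of radius $1/\tau$ whose doubles lie in $O$ and have bounded overlap. On each double, $e^{\tau\phi}$ varies by a bounded factor. The layer $\Sigma_\delta$ fills at most a fraction $C\delta\tau$ of each ball. Summing the squares of \eqref{meyers}, we find
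\[
\|e^{\tau\phi}\nabla v\|_{L^2(K\cap\Sigma_\delta)}\leq C(\delta\tau)^q\tau\|e^{\tau\phi}v\|_{L^2(O)}=C\|e^{\tau\phi}v\|_{L^2(O)} .
\]
For large $\tau$ this term is absorbed in \eqref{absorb}. The ball $B(-e_n,1)$ lies in $O$, and $\phi\geq1/3$ there. By \eqref{moser}, it follows that $|v|\leq Ce^{-\tau/12}$ in $B(-e_n,1/2)$.

We return to the original variables and set $V=B(-re_n,cr)$ with $c$ small. The segments joining $-c_1he_n$ to the points of $V$ stay in $\Omega_k$, at distance at least $c'h$ from the interface. Along each of them we apply the three ball inequality to a chain of at most $Cr/h$ balls of radius comparable to $h$. This gives \eqref{goal}.
\end{proof}

\section{Propagation of information and applications}\label{s:global}

\subsection{Proof of Theorems~\ref{t:regular} and \ref{t:general}}

We show that the time needed to reach a point is a subsolution of the eikonal equation. We distinguish two cases.
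\begin{itemize}
\item \emph{Case I: $\Hc^{n-1}$-almost every point of $S$ is regular.} Only the exponent $p=1$ is called allowed, and $S_*$ is the set of points of $S$ that are not regular.
\item \emph{Case II: the general case.} Every $p\geq1$ is allowed, and $S_*$ is the set of points that belong to at least three of the sets $\overline\Omega_j$.
\end{itemize}
In both cases $\Hc^{n-1}(S_*)=0$. In Case II this follows from Rademacher's theorem: $\Omega_j$ has density $1/2$ at $\Hc^{n-1}$-almost every point of $\partial\Omega_j$, and three disjoint sets cannot all have density $1/2$ at the same point.

For $x\in\M\setminus S$, consider the infimum of the times $T$ such that $V\dep_{T,p}\Oc$ for some neighborhood $V$ of $x$ and some allowed $p$. Let $\psi(x)$ be the minimum of this number and $\Lc+1$. By compactness and Lemma~\ref{l:rules}, if $U\subset\M\setminus S$ is compact, $V$ is open in $\M$ and $p$ is allowed, then
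\begin{equation}\label{propag}
V\dep_{T,p}U\quad\Longrightarrow\quad\psi\leq\sup_U\psi+T\quad\text{on }V\setminus S .
\end{equation}

\smallskip\noindent\textbf{Step 1: Inside each $\Omega_j$.} Let $x_0$, $\epsilon$ and $R$ be as in Proposition~\ref{p:inside}, and let $x\neq x'$ be close to $x_0$. Divide the segment $[x,x']$ into $l$ equal parts, of length $Rr$. For large $l$, that proposition and Lemma~\ref{l:rules}(1) give
\[
B(x',2r)\dep_{(1+\epsilon)|x-x'|,\,1}B(x,2r).
\]
Since $r$ is arbitrarily small, we deduce that $\psi(x')\leq\psi(x)+(1+\epsilon)|x-x'|$. So $\psi$ is locally Lipschitz in $\M\setminus S$, and it satisfies \eqref{eikonal} wherever it is differentiable. As $\Omega_j$ is a Lipschitz set, $\psi|_{\Omega_j}$ extends to a Lipschitz function $\psi_j$ on $\overline\Omega_j$.

\smallskip\noindent\textbf{Step 2: Across the interfaces.} A point $x_0\in(S\cap\Int\M)\setminus S_*$ belongs to exactly two closures $\overline\Omega_j$ and $\overline\Omega_k$. We apply \eqref{propag} to the sets given by Proposition~\ref{p:regular} in Case I, and by Proposition~\ref{p:rough}(2) in Case II. Letting $\epsilon\to0$, we get $\psi_k(x_0)\leq\psi_j(x_0)$. By symmetry, equality holds.

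The $\psi_j$ thus define a single function on $\Int\M\setminus S_*$. In a chart, this function is Lipschitz, with a uniform constant, on every segment of $\Int\M$ that avoids $S_*$. Since $\Hc^{n-1}(S_*)=0$, almost every line parallel to a coordinate axis avoids $S_*$. Hence $\psi\in W^{1,\infty}(\Int\M)$. It therefore extends to a Lipschitz function on $\M$ that satisfies \eqref{eikonal}.

\smallskip\noindent\textbf{Step 3: Comparison with the distance.} By Proposition~\ref{p:source} and continuity, $\psi=0$ on $\supp\nu$. The definition of the distance gives $\psi\leq\Lc$ on $\M$. In particular the truncation at $\Lc+1$ plays no role. By Lemma~\ref{l:rules}(2), for every compact $U\subset\M\setminus S$ and every $T_0>\Lc$, we have $U\dep_{T_0,p}\Oc$ with an allowed $p$.

\smallskip\noindent\textbf{Step 4: Conclusion.} We combine Step 3 with Proposition~\ref{p:regular} at the regular points of $S$, and with Proposition~\ref{p:rough}(1) at the other points of $S$. For every $T_0>\Lc$, each point of $\M$ then has a neighborhood $V$ with $V\dep_{T_0,p}\Oc$. We can take $p=1$ if all points of $S$ are regular, and $p=p_0$ in Case I. In Case II, $p$ depends on the point and on $T_0$.

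Given $T>2\Lc$, we choose $T_0\in(\Lc,T/2)$, extract a finite cover of $\M$ and take the largest of the corresponding exponents. Parts 2 and 3 of Lemma~\ref{l:rules} give \eqref{main}. \qed

\subsection{Proof of Corollary~\ref{c:control}}

Let $L=\log(2+\en u/\|\Oc u\|_{L^2(0,T)})$, which is finite by \eqref{main}. If $L\geq2\kappa$, the stability estimate follows from \eqref{main} with $\kappa\mu^p=L/2$. Otherwise it is trivial.

The control statement follows by the duality argument of \cite{Rob95}. We may assume that all functions are real. Set $[u,z]=(\partial_tu,z)_{L^2}-(u,\partial_tz)_{L^2}$. For a free wave $z$ of finite energy, \eqref{main} with $\mu=C'/\epsilon$ and $C'$ large gives
\[
|[u,z](0)|\leq\|(z,\partial_tz)(0)\|_{L^2\times H^{-1}}\leq Ce^{C/\epsilon^p}\|z\|_{L^2((0,T)\times\omega)}+\epsilon\|(z,\partial_tz)(T)\|_{H^1\times L^2}.
\]
By the Hahn--Banach theorem, there is $f$ of norm at most $Ce^{C/\epsilon^p}$ such that, for all $z$,
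\[
\Big|[u,z](0)+\int_0^T\!\!\int_\omega fz\,d\mathrm{Vol}_g\,dt\Big|\leq\epsilon\|(z,\partial_tz)(T)\|_{H^1\times L^2}.
\]
If $Pu=\mathbf 1_\omega f$, the left hand side equals $|[u,z](T)|$. The result follows. \qed

\subsection{Optimality of the time}\label{s:sharp}

Let $T<2\Lc$. At time $T/2$, prescribe nonzero data supported near a point at distance $\Lc$ from $\supp\nu$. By finite speed of propagation, the solution vanishes near $\supp\nu$ for $0<t<T$. So uniqueness fails.

At $T=2\Lc$, no increasing function $F(\mu)$ can replace $e^{\kappa\mu^p}$ in \eqref{main} for all open sets $\omega$. To see this, take $P=\partial_t^2-\partial_x^2$ on $\M=[0,2]$ and
\[
\omega=\bigcup_{i\geq1}(1-2^{-i},\,1-2^{-i}+\epsilon_i),\qquad0<\epsilon_i<2^{-i-1},
\]
so that $\Lc=1$. Fix $0\neq f\in C_0^\infty(0,1)$, and consider the wave with data $(f(2^j(2-x)),0)$ at $t=1$. For $0<t<2$, it is bounded by $\sup|f|$ and supported in $\{x>1-2^{-j}\}$. With $\mu=4^j$, the estimate would give
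\[
2^{-j/2}\leq CF(4^j)\Big(\sum_{i\geq j}\epsilon_i\Big)^{1/2}+C2^{-3j/2}.
\]
If the $\epsilon_i$ decrease fast enough, this is false for large $j$, whatever the constant $C$.

\appendix

\section{A few facts on elliptic equations}\label{s:appendix}

Let $\mathbf a$ be a real, symmetric, bounded and uniformly elliptic matrix in an open subset of $\R^d$. In the article $d=n+1$. Solutions are weak $H^1$ solutions of $\dv(\mathbf a\nabla v)=0$.

Solutions are continuous, and nonnegative subsolutions $w$ satisfy \cite[Chapter 8]{GT}
\begin{equation}\label{moser}
\sup_{B_{r/2}}w\leq Cr^{-d/2}\|w\|_{L^2(B_r)} .
\end{equation}
This applies to $w=(|v|-c)_+$ for $c\geq0$, and also to its extension by zero across a part of the boundary on which $v$ satisfies the Dirichlet condition.

By Meyers' theorem \cite{Mey63}, the gradient of a solution is locally integrable to a power larger than $2$. Combined with the inequalities of H\"older and Caccioppoli, this gives $q>0$ such that
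\begin{equation}\label{meyers}
\|\nabla v\|_{L^2(E)}\leq\frac Cr\left(\frac{|E|}{|B_r|}\right)^q\|v\|_{L^2(B_{2r})}\qquad\text{for all measurable }E\subset B_r .
\end{equation}
The constants in \eqref{moser} and \eqref{meyers} depend only on $d$ and on the ellipticity bounds.

We write $\Hc^t_\infty(E)=\inf\sum r_i^t$, where the infimum is taken over the coverings of $E$ by balls of radii $r_i$.

\begin{lem}[{\cite[Theorems 2.1 and 5.1]{LM18}}]\label{l:LM}
Let $\mathbf a$ be Lipschitz in $B_3$, and let $E\subset B_2$ satisfy $\Hc^t_\infty(E)\geq c>0$. If $t>d-1$, every solution in $B_3$ satisfies
\[
\sup_{B_2}|v|\leq C\big(\sup_E|v|\big)^\theta\big(\sup_{B_3}|v|\big)^{1-\theta}.
\]
If $t=d-1$, the same inequality holds with $\nabla v$ in place of $v$. The constants $C$ and $\theta\in(0,1)$ depend only on $d$, $t$, $c$ and the ellipticity and Lipschitz bounds of $\mathbf a$.
\end{lem}

For the uniformity in $\mathbf a$, see also Proposition 4.1 and Section 4.3 of \cite{LM18}. The case $E=B_1$ is the classical three ball inequality. Rescaling a small ball to unit size only decreases the Lipschitz bound, so the constants are uniform at small scales.

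\begin{lem}[{\cite[Theorem 3.1]{FLVW16}}]\label{l:three}
Assume that, near the origin, $\mathbf a$ is Lipschitz on each side of the hyperplane $\{x_n=0\}$. There is $\theta\in(0,1)$ with the following property. Every small neighborhood $W$ of $0$ contains a neighborhood $W'$ of $0$ and a compact set $K\subset\{x_n>0\}$ such that all solutions in $W$ satisfy
\[
\|v\|_{L^2(W')}\leq C_W\|v\|_{L^2(K)}^\theta\|v\|_{L^2(W)}^{1-\theta}.
\]
\end{lem}

This is the three region inequality of \cite{FLVW16}, which rests on the Carleman estimate of \cite{DFLVW17}. In the notation of \cite{FLVW16} we take $R_1=R_2$. The exponent $R_2/(2R_1+3R_2)$ then equals $1/5$, and the regions shrink to the origin as $R_1\to0$. Local and rescaled versions are stated in \cite[Section 2]{CW20}.

\end{document}
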